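\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{On the structure and deformations of\\ Lorentzian tori without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition for a Lorentzian torus with a Killing field to have no conjugate points. We then drop the Killing field. A Lorentzian torus without conjugate points is either flat, or obtained from a torus with a Killing field $K$ by adding a multiple of $K\otimes K$ to the inverse metric. In particular, Hopf's theorem holds for complete Lorentzian tori. Near the Clifton--Pohl torus our description is exact. It yields real-analytic tori without conjugate points and without any Killing field, which answers a question of Mehidi.
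\end{abstract}

\section{Introduction}

A Riemannian torus without conjugate points is flat, by theorems of E.~Hopf \cite{H} and of Burago and Ivanov \cite{BI}. Bavard and Mounoud \cite{BM1} found a Lorentzian counterexample: the Clifton--Pohl torus, which is the quotient by a homothety of
\[
g_{CP}=\frac{2\,dX\,dY}{X^2+Y^2},\qquad (X,Y)\in\R^2\setminus\{0\}.
\]
Mounoud \cite{Mo1} deformed it in a two-parameter family, and Mehidi \cite{Me} in an infinite-dimensional one. All these examples have a Killing field and are geodesically incomplete. Whether there are examples without a Killing field is left open in \cite{Me}, and whether there are complete non-flat ones is left open in \cite{PJC}. We answer both questions.

Throughout, metrics are smooth, and the torus $T$ is oriented and time-oriented. Every compact connected Lorentzian surface is finitely covered by such a torus, and coverings do not affect conjugate points. We write $\nu$ for the area form and $\kappa$ for the curvature.

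Let $T$ be non-flat, with a Killing field $K\ne0$. The flow of $K$ is a free circle action \cite[Theorem 3.25]{BM2}. On the universal cover $\widetilde T$, define $x$ by $dx=i_K\nu$. Then $g(K,K)=f(x)$ with $f$ periodic, and $\kappa=f''/2$. A \emph{band} is a component of $\{f\ne0\}$. It is \emph{of type II} if its two boundary orbits belong to different null foliations. The main theorem of \cite{Me} says that $T$ has no conjugate points under five hypotheses:
\begin{itemize}\itemsep0pt
\item[(i)] $f$ has zeros, all of them simple;
\item[(ii)] $f$ has one critical point in each band;
\item[(iii)] $\kappa$ is monotone between consecutive critical points;
\item[(iv)] $f$ is symmetric about its critical points;
\item[(v)] all bands are of type II.
\end{itemize}
Our first result replaces them by a characterization.

\begin{theorem}\label{A}
A non-flat torus $(T,K)$ has no conjugate points if and only if:
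\begin{itemize}\itemsep0pt
\item[(a)] $f$ has zeros, they are all simple, and all bands are of type II;
\item[(b)] in each band, $f'$ vanishes only where $|f|$ reaches its maximum on that band;
\item[(c)] for each ordered pair $(B,B')$ of bands with a common end $z$, the function
\begin{equation}\label{L}
L(E)=\int_B\frac{dx}{\sqrt{E+|f|}}+2\left|\int_z^{x(E)}\frac{dx}{\sqrt{E-|f|}}\right|,\qquad 0<E<\max_{B'}|f|,
\end{equation}
is non-decreasing. Here $x(E)$ is the point of $B'$ nearest to $z$ where $|f|=E$.
\end{itemize}
\end{theorem}

Conditions (a) and (b) sharpen the obstructions of \cite[Theorem 5.29]{BM2}; in particular, the simplicity of the zeros is a conclusion. Condition (c) is an explicit form of the criterion that Mehidi states in terms of solutions of the Jacobi equation \cite[\S4.2]{Me}.

We say that $f$ has \emph{equal slopes} if $|f'|$ takes the same value at all its zeros. Under (i), this is necessary for the absence of conjugate points \cite[Theorem 1.3]{Me}. We call a torus as in Theorem \ref{A} \emph{strict} if moreover $\inf L'>0$ for every pair $(B,B')$, and the critical points of $f$ are non-degenerate.

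\begin{corollary}\label{mono}
Assume (i), (ii), (iii) and (v). Then $T$ has no conjugate points if and only if $f$ has equal slopes. In that case $T$ is strict, unless $\kappa$ is constant on some band.
\end{corollary}

For example, the Clifton--Pohl torus, for which $f=\sin 2x$, is strict.

\begin{corollary}\label{conf}
Every torus $(T,K)$ that satisfies (a) and has equal slopes is conformal to a torus without conjugate points.
\end{corollary}

Mounoud \cite{Mo2} asked this for $f=\sin x\,(1+c\sin x)$ with $|c|<1$, noting that it was known for $|c|<1/8$. We now turn to arbitrary metrics.

\begin{definition}
A Lorentzian metric $g$ on $T$ is \emph{balanced} if
\[
g^{-1}=h^{-1}+\varphi\,K\otimes K ,
\]
where $\varphi\in C^\infty(T)$, and $h$ is a Lorentzian metric with Killing field $K$ that satisfies (a) and has equal slopes.
\end{definition}

\begin{theorem}\label{B}
A Lorentzian torus without conjugate points is flat or balanced. In the second case, its closed null geodesics are the null orbits of $K$. They are all incomplete, and one turn multiplies their velocities by the same factor.
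\end{theorem}

\begin{corollary}\label{hopf}
A Lorentzian torus without conjugate points is flat if it is null complete, or if its metric is homotopic to a flat one. The metrics without conjugate points form a nowhere dense set for the $C^\infty$ topology.
\end{corollary}

This covers the class A tori, for which flatness was suggested in \cite{PJC}. Flatness was known for tori with a timelike Killing field \cite{GPR}, and the statement on homotopy was known for tori with any Killing field \cite{BM2}. Theorem \ref{B} has a local converse.

\begin{theorem}\label{C}
Let $g_0$ be a strict metric with Killing field $K$. In some $C^\infty$ neighbourhood of $g_0$ in the space of all Lorentzian metrics, a metric has no conjugate points if and only if it is balanced. In particular, $g_0^{-1}+\varphi K\otimes K$ defines a metric without conjugate points for every sufficiently small $\varphi\in C^\infty(T)$.
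\end{theorem}

\begin{corollary}\label{noK}
Arbitrarily close to the Clifton--Pohl metric, there are real-analytic metrics without conjugate points that have no non-zero Killing field on any open set.
\end{corollary}

Theorem \ref{C} extends the stability theorem of \cite{Me} from metrics with a Killing field to all metrics. It is necessarily local, since by Theorem \ref{A} a balanced metric can have conjugate points. We do not give an explicit criterion for balanced metrics far from those with a Killing field.

\paragraph{Strategy of the proofs.}
If $Y$ is a Jacobi field along a geodesic $\gamma$, then $w=\nu(\dot\gamma,Y)$ satisfies
\begin{equation}\label{J}
\ddot w+\epsilon\kappa w=0,\qquad \epsilon=g(\dot\gamma,\dot\gamma).
\end{equation}
We call the solutions \emph{Jacobi functions}. The geodesic has conjugate points exactly when a non-zero Jacobi function vanishes twice. Unless stated otherwise, non-null geodesics have $\epsilon=\pm1$.

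With a Killing field, $L$ is the length of a maximal geodesic tangent to $K$, and the sign of $L'$ detects conjugate points. In general, an incomplete closed null geodesic has an ideal end point, from which a pencil of geodesics issues. In the Killing case this point is a saddle of the extension built in \cite{BM1,BM2}. The absence of conjugate points forces each pencil to refocus at the next ideal point, with hyperbolic angles preserved. The boosts around these points then fit together into the field $K$.

When there is no such geodesic, we apply Hopf's integral argument to timelike and spacelike geodesics at once, so that the curvature terms cancel. The unit bundle is not compact, so cut-offs are needed, as in Riemannian versions of the argument on open surfaces \cite{BE}. We get them from Denjoy's inequality. The link between null completeness and circle diffeomorphisms is due to Carri\`ere and Rozoy \cite{CR}.

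Section \ref{s2} describes the geometry near closed null geodesics, and Section \ref{s3} contains two lemmas on equation \eqref{J}. Theorems \ref{A}, \ref{B} and \ref{C}, with their corollaries, are proved in Sections \ref{s4}, \ref{s5} and \ref{s6} respectively.

\section{Closed null geodesics of a Lorentzian torus}\label{s2}

\subsection{Strips}

Let $\F_1,\F_2$ be the null foliations; see \cite{HH} for the classical facts on foliations of surfaces used below. Suppose that one of them has a closed leaf, and let $\tau$ be the corresponding deck transformation.

In the cylinder $\widetilde T/\langle\tau\rangle$, the closed leaves of each foliation are essential circles and form a closed set. These two sets are disjoint, because all intersections of a closed leaf of $\F_1$ with one of $\F_2$ would have the same sign. A \emph{strip} is the preimage in $\widetilde T$ of a component of the complement of their union. It is bounded by two $\tau$-invariant null geodesics. Strips exist as soon as the foliation we started with also has a non-closed leaf.

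\begin{lemma}\label{strip}
For each strip $\Omega$ there is a diffeomorphism $(\xi_1,\xi_2):\Omega\to\R^2$ such that $\xi_i$ is constant on the leaves of $\F_i$ and $\tau$ is the translation by $(1,1)$.
\end{lemma}

\begin{proof}
The annulus $\Omega/\langle\tau\rangle$ contains no closed leaf. So each boundary circle is approached by circles transverse to both foliations; fix one of these, $c$. By the Poincar\'e--Bendixson theorem, each end of a leaf crosses a boundary circle or spirals towards one. An oriented leaf crosses a transverse circle in one direction only. Hence its two ends go to different boundary circles, and it meets $c$ exactly once.

Parametrize the lift of $c$ so that $\tau$ adds $1$, and let $\xi_i$ be the parameter at which the leaf of $\F_i$ meets it. On a leaf of $\F_2$, the function $\xi_1$ is strictly monotone. Near each boundary circle one foliation spirals while the other crosses, so each end of this leaf meets a given leaf of $\F_1$ infinitely often in the annulus. Thus $\xi_1$ takes all real values on it.
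\end{proof}

The curves $c_s=\{\xi_1-\xi_2=s\}$ are $\tau$-invariant and non-null, and they tend to the two boundary components as $s\to\pm\infty$. We call their causal type \emph{longitudinal}, and the opposite type \emph{transversal}. Any $\tau$-invariant non-null curve in $\Omega$ is longitudinal, since $\xi_1-\xi_2$ has a critical point on it. A transversal geodesic, maximal in $\Omega$, crosses each $c_s$ exactly once.

\subsection{Ends of geodesics}

Let $\ell$ be a $\tau$-invariant null geodesic with affine parameter $u$, and let $N$ be the null field along $\ell$ with $g(\dot\ell,N)=1$. In the coordinates $(u,v)\mapsto\exp_{\ell(u)}(vN)$ we have
\[
g=2\,du\,dv+A\,du^2,\qquad A=v^2\alpha(u,v).
\]
A geodesic on which $u$ is not constant is a graph $v(u)$, and its equations are
\begin{equation}\label{ode}
v'=m-\tfrac12A,\qquad m'=-A_v\,m,\qquad (\log|\dot u|)'=\tfrac12A_v,\qquad g(\dot\gamma,\dot\gamma)=2m\dot u^2 .
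\end{equation}
A variation $\delta v$ of the graph gives the Jacobi function $\pm\dot u\,\delta v$.

If $\ell$ is complete, we normalize $u$ so that $\tau(u,v)=(u+1,v)$. The chart is then defined for $|v|$ small. If $\ell$ is incomplete, we take $u\in(0,\infty)$. Then $\tau(u,v)=(\mu u,v/\mu)$ with a \emph{multiplier} $\mu\ne1$, and the chart is defined for $|uv|$ small. In this case $\ell$ projects to a hyperbolic closed leaf, which nearby leaves approach as $u\to0$. In both cases $\alpha$ is $\tau$-invariant.

\begin{lemma}\label{end}
Let $\ell$ be incomplete.
\begin{enumerate}\itemsep0pt
\item For $(q,m_0)\in\R^2$, there is a unique solution $(v,m)$ of \eqref{ode} tending to $(q,m_0)$ as $u\to0$. It depends smoothly on $(q,m_0)$. Every solution with $v$ bounded as $u\to0$ arises in this way.
\item If $m_0\ne0$, this end of the geodesic has finite length, and $|\dot u|\to p=|2m_0|^{-1/2}$. The \emph{end coordinates} $(q,p)$ are local coordinates on the space of geodesics of a given type, and $\tau(q,p)=(q/\mu,\mu p)$.
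\item Let $t$ be the arc length from the end. The Jacobi function of a variation $(\delta q,\delta p)$ has $w(0)=\pm p\,\delta q$. If $\delta q=0$, it has $\dot w(0)=\pm\delta p/p$. Hence the Wronskian is the form $\pm\,dq\wedge dp$.
\item A transversal geodesic of a strip bounded by $\ell$ either crosses $\ell$ or has end coordinates at $\ell$.
\item If $g_n\to g$ smoothly, the end coordinates and arc lengths for $g_n$ converge to those for $g$, locally uniformly with all derivatives. Here $u=1$ on a fixed transversal to $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
By invariance, $\partial_v^k\alpha=O(u^k)$ in the chart. So every $\partial_v^kA$ is bounded when $v$ is bounded and $u$ is small. The integral form of \eqref{ode} can therefore be solved from $u=0$ by Picard iteration, with smooth dependence on the data. The equation for $m$ is linear, so $m$ has a limit whenever $v$ is bounded. This gives 1 and 2.

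Since $\kappa$ is bounded, Jacobi functions extend in a $C^1$ way to $t=0$. We have $\delta v\to\delta q$, and if $\delta q=0$ then $\delta v\sim u\,\delta m_0$, where $u\sim pt$. This gives 3.

For 4, we may assume that the strip lies in $v>0$, by changing $g$ into $-g$. The curves $uv=\text{const}$ near $\ell$ have negative norm, so transversal means $m>0$. Then $(uv)'>0$, so $u$ decreases as the geodesic approaches $\ell$. Moreover $(1/v)'\le\frac12\sup|\alpha|$. Starting from a point where $uv$ is small, it follows that $v$ stays bounded above as $u$ decreases. So either $v$ vanishes or 1 applies.

For 5, the hyperbolic leaf $\ell$ persists. The functions $A_n$ converge locally smoothly on $u>0$, with uniform bounds on each $\partial_v^kA_n$. Dominated convergence and Gronwall's lemma conclude.
\end{proof}

The geodesics with $q=0$ form the \emph{pencil} of $\ell$. Those that enter an adjacent strip are transversal in it. For $U>0$, let $\gamma_{U,V}$ be the geodesic with $q=0$ and $m_0=V/U$, affinely parametrized so that $u\to0$ and $\dot u\to U$ as $t\to0$. Its velocity has norm $2UV$. Put $\Exp_\ell(U,V)=\gamma_{U,V}(1)$ when this is defined.

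\begin{lemma}\label{gauss}
The map $\Exp_\ell$ is smooth, and $\tau\circ\Exp_\ell(U,V)=\Exp_\ell(\mu U,V/\mu)$. It is a local diffeomorphism along $\{V=0\}$, which it sends onto $\ell$. Moreover
\[
(\Exp_\ell^*g)(U\partial_U+V\partial_V,\,\cdot\,)=d(UV).
\]
\end{lemma}

\begin{proof}
Smoothness follows from \eqref{ode} and Lemma \ref{end}. On $V=0$ we have $u=U$, $v=0$ and $\partial_Vv=1$. For the Jacobi field $Y$ of a variation of $(U,V)$, the function $g(\dot\gamma,Y)$ has derivative $\delta(UV)$ and tends to $0$ as $t\to0$. Evaluate it at $t=1$.
\end{proof}

\section{Two lemmas on the Jacobi equation}\label{s3}

Call a maximal geodesic \emph{critical} if it has a positive Jacobi function $w$ such that $\int dt/w^2$ diverges at both ends. For any Jacobi function $w_1$, the derivative of $w_1/w$ is a constant times $w^{-2}$. So on a critical geodesic, every Jacobi function independent of $w$ has a zero.

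Consequently a geodesic is not critical if it has two independent nowhere vanishing Jacobi functions. This holds in particular if it has one, $w$, with $\int dt/w^2$ finite at one end.

The next lemma is in the spirit of Eberlein's study of bounded Jacobi fields \cite{E}.

\begin{lemma}\label{limit}
Let $g_n\to g$ smoothly on $T$, where $g$ has no conjugate points, and let $\gamma_n$ be a geodesic of $g_n$ with conjugate points. Then, along a subsequence, suitable tangent lines of the $\gamma_n$ converge to a tangent line of a critical geodesic of $g$.
\end{lemma}

\begin{proof}
Parametrize all geodesics, null or not, by the arc length $s\in\R$ of a fixed Riemannian metric. This gives a flow on the compact bundle of directions. Write $dt=\rho\,ds$, $\psi=\rho'/\rho$ and $w=\rho^{1/2}W$. Then \eqref{J} becomes
\[
W''+QW=0,\qquad Q=\kappa\,g(\gamma',\gamma')+\tfrac12\psi'-\tfrac14\psi^2 ,
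\]
and $ds/W^2=dt/w^2$. The flow, and the function $Q$ on the bundle of directions, depend continuously on the metric.

On $\gamma_n$, take $W_n>0$ between two consecutive zeros $a_n<0<b_n$, with maximum $W_n(0)=1$. Passing to a limit, we get a geodesic of $g$ and a solution $W$ with $W(0)=1$ and $0<W\le1$ on an interval $(a,b)$, vanishing at each finite end of it. So $\int ds/W^2$ diverges at both ends of $(a,b)$, and every solution independent of $W$ vanishes in $(a,b)$.

If $a$ or $b$ were finite, a solution vanishing just outside $[a,b]$ would have two zeros. Hence $(a,b)=\R$, and the geodesic is critical.
\end{proof}

A \emph{null rectangle} is a compact rectangle in null coordinates. A curve in it is \emph{monotone} if both coordinates are non-decreasing along it.

\begin{lemma}\label{rect}
Let $g$ have no conjugate points, and let $\mathcal R\subset\widetilde T$ be a null rectangle with lowest corner $o$ and area $|\mathcal R|$.
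\begin{enumerate}\itemsep0pt
\item The geodesics from $o$ foliate $\mathcal R\setminus\{o\}$, and they maximize length among monotone curves with the same ends.
\item Monotone curves in $\mathcal R$ have length at most $e^{\|\kappa\|_\infty|\mathcal R|}\sqrt{2|\mathcal R|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first point is the Lorentzian Hadamard--Cartan argument \cite{BEE}. The vectors $Y$ with $\exp_o([0,1]Y)\subset\mathcal R$ form a compact star-shaped set. On this set $\exp_o$ is a local homeomorphism to $\mathcal R$, hence a covering, hence a homeomorphism. The Gauss lemma gives maximality.

For the second point, write $g=\pm2J\,d\xi_1d\xi_2$, so that $|\partial_1\partial_2\log J|=|\kappa|J$. Integrating, we get $J=J_1(\xi_1)J_2(\xi_2)e^{\psi}$ with $|\psi|\le\|\kappa\|_\infty|\mathcal R|$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Tori with a Killing field}\label{s4}

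\subsection{Lengths of geodesics and conjugate points}

Choose a coordinate $y$ on $\widetilde T$ with $K=\partial_y$. Then
\[
g=f\,dy^2+2b\,dx\,dy+a\,dx^2,\qquad b^2-af=1,
\]
where $a,b,f$ are periodic functions of $x$. At a zero of $f$ we have $b=\pm1$, and this sign tells which null foliation contains the orbit. So a band is of type II when $b$ has opposite signs at its two ends.

Along a geodesic, the Clairaut constant $C=g(K,\dot\gamma)=f\dot y+b\dot x$ is preserved, and
\[
\dot x^2+\epsilon f(x)=C^2=:E,\qquad \ddot x=-\tfrac12\epsilon f'(x),\qquad
\dot y=\frac{C-b\dot x}{f}=\frac{\epsilon-a\dot x^2}{C+b\dot x}.
\]
In particular, $\dot x$ is a Jacobi function.

Suppose $C\ne0$. When $x$ arrives at a zero of $f$, we have $b\dot x=\pm C$. If $b\dot x=C$, then $\dot y$ stays bounded and the geodesic goes on. If $b\dot x=-C$, the geodesic cannot reach that orbit, so its maximal domain ends; we say that it is \emph{stopped}. Elsewhere it always goes on. A non-null geodesic with $C=0$ stays in one band, and $\dot x\ne0$ on it.

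\begin{lemma}\label{len}
Let $\gamma:(t_-,t_+)\to\widetilde T$ be a non-null geodesic, stopped at both ends, on which $\dot x$ vanishes exactly once. Let $L(E)$ be the length of the nearby geodesics, as a function of $E$. Then $\gamma$ has no conjugate points if and only if $L'(E)\ge0$, and it is not critical if $L'(E)>0$. The Jacobi function with $j(t_-)=0$ and $\dot j(t_-)=1$ satisfies
\begin{equation}\label{term}
j(t_+)=2EL'(E).
\end{equation}
\end{lemma}

\begin{proof}
Let $x(t,E)$ be the solution with $\dot x=0$ at $t=0$. Then $w=\partial_Ex$ is a Jacobi function. Differentiating the energy relation gives $2(\dot x\dot w-\ddot xw)=1$, so $\vartheta=w/\dot x$ satisfies $\dot\vartheta=1/(2\dot x^2)$. Thus $\vartheta$ increases from a value $\vartheta_-$ to $+\infty$ on $(t_-,0)$, and from $-\infty$ to a value $\vartheta_+$ on $(0,t_+)$.

The values $x(t_\pm(E),E)$ do not depend on $E$. Hence $t_\pm'=-\vartheta_\pm$ and $L'=\vartheta_--\vartheta_+$. The function $w-c\dot x$ has two zeros exactly when $\vartheta_-<c<\vartheta_+$, and it has none when $\vartheta_+<c<\vartheta_-$. This proves the first two claims.

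Finally, $j=2\dot x(t_-)(w-\vartheta_-\dot x)$ and $\dot x(t_-)\dot x(t_+)=-E$, which gives \eqref{term}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Assume first that there are no conjugate points. Then:
\begin{itemize}
\item[$(*)$] If $E>0$ is a regular value of $\epsilon f$, every bounded component of $\{\epsilon f<E\}$ contains a zero of $f$ with $b=1$ and a zero with $b=-1$.
\end{itemize}
Otherwise, for one choice of $C=\pm\sqrt E$, a geodesic would run from one end of the component to the other, and $\dot x$ would vanish twice.

Since $f$ is periodic and non-constant, such components exist, so both kinds of zeros occur. They form disjoint closed periodic sets. Hence the bands of type II form a discrete sequence. Let $B,B'$ be two consecutive ones, in either order, and let $I$ be the compact interval between them. Then $b$ is constant on the zeros in $I$.

Two bands in $B\cup I\cup B'$ cannot have the same sign, since $(*)$ would fail between them for small $E$. So $B$ and $B'$ have opposite signs, and $f=0$ on $I$. By $(*)$ again, in each band $|f|$ is non-decreasing from either end up to its maximum, and constant between any two maximum points.

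Let $z$ be the end of $B'$ in $I$, let $\epsilon$ be the sign of $f$ on $B'$, and let $M'=\max_{B'}|f|$. For $0<E<M'$ with $f'(x(E))\ne0$, take a geodesic of type $\epsilon$ turning at $x(E)$. In one time direction it is stopped at $z$. In the other it passes $I$, crosses $B$, and is stopped at the far end of $B$. Its length is given by \eqref{L}, with $B\cup I$ in place of $B$. By Lemma \ref{len}, $L'(E)\ge0$.

Suppose that $|f|$ has a critical value in $(0,M')$ between $z$ and the first maximum point. By Sard's theorem, some such value $E_1$ is followed by an interval of regular values. As $E$ decreases to $E_1$, Fatou's lemma gives $L(E)\to\infty$, because $E_1-|f|$ vanishes to second order at the critical point. This contradicts $L'\ge0$. So (b) holds, and $L$ is non-decreasing on all of $(0,M')$.

In particular $L$ is bounded as $E\to0$, so $\int_B|f|^{-1/2}dx<\infty$. Both ends of $B$ are therefore simple zeros, and $I$ is a point. This proves (a) and (c).

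Conversely, assume (a), (b) and (c), and consider a non-null geodesic. If $\dot x$ has no zero, Sturm's theorem excludes conjugate points. If $\dot x\equiv0$, then $\epsilon f$ is at a maximum, so $\epsilon\kappa\le0$ along the geodesic. Otherwise the geodesic turns at a point where $\epsilon f=E>0$ and $f'\ne0$. It is then one of the geodesics above, and Lemma \ref{len} applies.
\end{proof}

\subsection{Examples}

\begin{proof}[Proof of Corollary \ref{mono}]
Equal slopes are necessary by \cite[Theorem 1.3]{Me}. Assume them, fix $(B,B')$, and let $\epsilon$ be the sign of $f$ on $B'$. Let $-M$ be the minimum of $\epsilon f$ on $B$.

Two arcs on which $f$ is monotone start from this minimum; let the first be the one going towards $B'$. On the $i$-th arc write $f'^2=F_i(s)$, where $s=\epsilon f$, so that $F_i'=2\epsilon f''$. By (iii), $F_i'$ is monotone. Since $F_i$ is positive and vanishes at both ends, it is concave. In particular the critical points of $f$ are non-degenerate, and
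\[
\sigma_i(s)=\sqrt{(s+M)/F_i(s)}
\]
is non-decreasing. Equal slopes give $\sigma_1(0)=\sigma_2(0)=:\sigma$.

We have $|dx|=\sigma_i\,ds/\sqrt{s+M}$ and $\int_{-M}^E\big((s+M)(E-s)\big)^{-1/2}ds=\pi$. Therefore
\[
L(E)=2\pi\sigma-\int_{-M}^0\frac{2\sigma-\sigma_1(s)-\sigma_2(s)}{\sqrt{(s+M)(E-s)}}\,ds
+2\int_0^1\big(\sigma_1(Et)-\sigma\big)\sqrt{\frac{E}{Et+M}}\,\frac{dt}{\sqrt{1-t}} .
\]
Each of the three terms, taken with its sign, is non-decreasing in $E$. The derivative of the second has a positive lower bound, unless $\sigma_1=\sigma_2=\sigma$ on $(-M,0]$. In that case $\kappa$ is constant on $B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conf}]
Scale $K$ so that $|f'|=1$ at the zeros, and let $2n$ be their number on the circle of orbits. Multiplying $g$ by a positive periodic function $\phi'(x)$ replaces $f\partial_x$ by $\phi_*(f\partial_x)$ and preserves the types of the bands. So it suffices to conjugate $f\partial_x$ to a field $f_1\partial_x$ to which Corollary \ref{mono} applies.

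Let $F$ be smooth and concave on $[0,1]$, equal to $1$ near $0$, with $F(1)=0$. Given $M>0$, put $F_M(s)=F(s/M)$ on $[0,M]$ and $F_M(s)=F(-s)$ on $[-1,0]$. Let $f_1$ be a periodic solution of $f_1''=F_M'(f_1)/2$ with $f_1'^2=F_M(f_1)$. It satisfies (i)--(iii) and has slopes $\pm1$. The principal value of $\int dx/f_1$ over $n$ periods is $2n\log M$. Choose $M$ so that this equals the principal value of $\oint dx/f$.

Let $\Theta$ and $\Theta_1$ be principal-value primitives of $1/f$ and $1/f_1$. Each maps every band diffeomorphically onto $\R$. Match the bands in order, respecting signs, and set $\phi=\Theta_1^{-1}\circ\Theta$ on each. This map is smooth across a zero $z$, because $\operatorname{sign}(x-z)\,e^{f'(z)\Theta}$ is a smooth coordinate there. By the choice of $M$, it descends to the circles.
\end{proof}

\section{The structure of tori without conjugate points}\label{s5}

In this section $g$ is any Lorentzian metric on $T$ without conjugate points.

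\subsection{Tori without strips}

\begin{proposition}\label{flat}
If each null foliation has either no closed leaf or only closed leaves, then $g$ is flat.
\end{proposition}

\begin{proof}
Orient the null foliations so that positive tangent vectors $Y_1,Y_2$ have $g(Y_1,Y_2)>0$. Let $\mathcal P\simeq T\times\R$ be the bundle of such pairs with $g(Y_1,Y_2)=1$. Let $H_i$ be the horizontal lift of $Y_i$. Both fields preserve the Liouville measure, which is the product of the area and of $d\log|Y_1|$. Put
\[
\mathcal D(\chi)=\int_{\mathcal P}(H_1\chi)^2+(H_2\chi)^2 .
\]

\emph{Step 1: there are $\chi_N\in C_c^\infty(\mathcal P)$, eventually equal to $1$ on any compact set, with $\mathcal D(\chi_N)\to0$.}

The foliation $\F_1$ is the suspension of a circle diffeomorphism, which either has irrational rotation number or is the identity. Choose a positive field $Z$ tangent to $\F_1$ whose flow $\phi_s$ covers the unit-speed rotation under a fibration $T\to\R/\mathbf Z$. Let $Z'$ be a non-vanishing field tangent to the fibres. Let $J_s$ be the Jacobian of $\phi_s$ for $\nu$. Then $|D\phi_sZ'|$ is comparable to $J_s$, uniformly in $s$.

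There are increasing integers $k_n$ such that $\log J_{k_n}$ is uniformly bounded. This is clear for the identity. In the irrational case it is Denjoy's inequality \cite[Chapter VI]{He}: at the denominators of the convergents of the rotation number, the logarithm of the derivative of the iterate is bounded by its total variation for the map itself. Put
\[
\rho_n=\int_0^{k_n}J_s\,ds .
\]
Then $\rho_n\to\infty$ uniformly, since $J_s$ is bounded below on the intervals $[k_i-1,k_i]$.

From $\partial_sJ_s=\dv(J_sZ)$ we get
\[
\dv(\rho_nZ)=J_{k_n}-1=O(1),
\]
and so $Z\rho_n=O(\rho_n)$. Next, $\log J_s=\int_0^s(\dv Z)\circ\phi_t\,dt$ gives $Z'\log J_s=O(\rho_n)$ for $0\le s\le k_n$. Hence $Z'\rho_n=O(\rho_n^2)$, and altogether $d\rho_n=O(\rho_n^2)$.

Define $\theta_n$ on $\mathcal P$ by $Y_1=e^{\theta_n}\rho_nZ$. Write $\nabla Z=\omega\otimes Z$, so that $\omega(Z)=\dv Z$, and let $Z^*$ be the null field with $g(Z,Z^*)=1$. Then
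\[
H_1\theta_n=-e^{\theta_n}\dv(\rho_nZ),\qquad
H_2\theta_n=-e^{-\theta_n}\rho_n^{-1}\big(\omega(Z^*)+Z^*\log\rho_n\big).
\]
Both are bounded, uniformly in $n$, on the layer $\{|\theta_n|\le1\}$. The volume of this layer does not depend on $n$.

Pass to a subsequence for which the layers are disjoint. Fix a smooth $\zeta:\R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. The function $\frac1N\sum_{n=N+1}^{2N}\zeta(\theta_n)$ has $\mathcal D=O(1/N)$, and it vanishes where $Y_1$ is large. The same construction for $\F_2$ gives a function vanishing where $Y_2$ is large. Let $\chi_N$ be the product of the two.

\emph{Step 2: Hopf's identity.}
For $\epsilon=\pm1$, the field $X_\epsilon=(H_1+\epsilon H_2)/\sqrt2$ generates the geodesic flow on the unit vectors $(Y_1+\epsilon Y_2)/\sqrt2$.

On a maximal geodesic, consider the Jacobi function equal to $1$ at a given point and vanishing at a later time. As this time tends to the forward end, finite or not, the function converges monotonically to a positive Jacobi function. The limit is independent of the given point, up to a factor. Its logarithmic derivative defines a measurable function $R_\epsilon$ on $\mathcal P$ with
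\[
X_\epsilon R_\epsilon+R_\epsilon^2+\epsilon\kappa=0 .
\]
By Riccati comparison $R_\epsilon$ is locally bounded, since orbits through a compact set exist for a uniform time in both directions.

For $\chi\in C_c^\infty(\mathcal P)$, the integral of $X_\epsilon(R_\epsilon\chi^2)$ vanishes. Therefore
\[
\int(X_\epsilon\chi-R_\epsilon\chi)^2=\int(X_\epsilon\chi)^2-\epsilon\kappa\chi^2 .
\]
When we add the identities for $\epsilon=1$ and $\epsilon=-1$, the curvature cancels and the right side becomes $\mathcal D(\chi)$. Taking $\chi=\chi_N$ shows that $R_\epsilon=0$ almost everywhere. The Riccati equation then gives $\kappa=0$.
\end{proof}

\subsection{The boundary of a strip}

\begin{proposition}\label{inc}
Both null geodesics bounding a strip $\Omega$ are incomplete.
\end{proposition}

\begin{proof}
Suppose that one of them, $\ell$, is complete; say it is a leaf of $\F_1$. Replacing $\tau$ by $\tau^{-1}$ if necessary, we may assume that $\ell$ is the side where $\xi_1-\xi_2\to-\infty$. Then $\xi_2$ extends to $\ell$, where we set $\xi_1=-\infty$. Let $o$ be the point of $\ell$ with $\xi_2=0$, and take $u(o)=0$.

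\emph{Step 1: geodesics close to $\ell$ are long.}
In \eqref{ode}, put $v=\eta\tilde v$, $m=\eta^2\tilde m$ and $u=\tilde u/\eta$. Let $\bar\alpha$ be the mean of the periodic function $\alpha(u,0)$. By averaging, as $\eta\to0$ the solutions and their first variations converge, on compact intervals, to those of
\[
\tilde v'=\tilde m-\tfrac12\bar\alpha\tilde v^2,\qquad \tilde m'=-2\bar\alpha\tilde v\tilde m .
\]
If $\bar\alpha\ne0$, this autonomous system has the solution
\[
\tilde v=\frac{2\tilde u}{\bar\alpha(1+\tilde u^2)},\qquad \tilde m=\frac{2}{\bar\alpha(1+\tilde u^2)^2}.
\]
Its variation by translation, $\delta\tilde v=\tilde v'$, changes sign twice. This would give conjugate points for small $\eta$. Hence $\bar\alpha=0$.

Let $\gamma_\eta$ be the geodesic leaving $o$ into $\Omega$, with $u$ increasing and $|m(0)|=\eta^2$, continued as long as it stays in $\Omega$. Both $\xi_1$ and $\xi_2$ increase along it. Its length element is $|2\tilde m|^{1/2}d\tilde u$, and $|\tilde m|\to1$ on compact intervals. So the length of $\gamma_\eta$ tends to infinity as $\eta\to0$. We now show that it is bounded.

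\emph{Step 2: $\gamma_\eta$ stays close to $\ell$.}
Order $\Omega\cup\ell$ by the two coordinates. Order intervals are null rectangles, possibly degenerate. For $z\le z'$, let $d(z,z')$ be the supremum of the lengths of monotone curves from $z$ to $z'$. It is $\tau$-invariant and satisfies the reverse triangle inequality. By Lemma \ref{rect}, $\gamma_\eta$ realizes $d(o,\cdot)$. Let $l(s)>0$ be the length of $c_s/\langle\tau\rangle$.

Let $z_1$ be the point of $\gamma_\eta$ with $\xi_2=1$, and let $e=d(o,z_1)$. Then $e\to0$ as $\eta\to0$. For $z\in\gamma_\eta$ beyond $z_1$ we have $\tau o\le z_1\le z$, so
\[
d(o,\tau^{-1}z)=d(\tau o,z)\ge d(z_1,z)\ge d(o,z)-e .
\]
On the other hand, $d(o,z)\ge d(o,\tau^{-1}z)+d(\tau^{-1}z,z)$. Hence $d(\tau^{-1}z,z)\le e$, and if $z\in c_s$ this forces $l(s)\le e$. The arc from $o$ to $z_1$ tends to $\ell$. So for any given $s$, the whole of $\gamma_\eta$ lies in $\{\xi_1-\xi_2<s\}$ once $\eta$ is small.

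\emph{Step 3: the length is bounded.}
Take such a $\gamma=\gamma_\eta$. An arc of $\gamma$ on which $k\le\xi_1\le k+1$ spans a null rectangle inside
\[
\{k\le\xi_1\le k+1,\ \ \xi_1-\xi_2<s+1\}.
\]
This set is a fundamental domain for $\tau$ in $\{\xi_1-\xi_2<s+1\}$, so its area tends to $0$ as $s\to-\infty$. By Lemma \ref{rect}, we can fix $s<0$, and then $\eta$, so that all these arcs have length at most $l(0)/2$.

Suppose that $\xi_1$ is unbounded on $\gamma$. The point $\hat z_k$ of $\gamma$ with $\xi_1=k\ge0$ satisfies $\hat z_k\ge(k,k)$. Following $c_0$ from $(0,0)$ to $(k,k)$, we get
\[
k\,l(0)\le d(o,\hat z_k)\le d(o,\hat z_0)+k\,l(0)/2 ,
\]
which is false for large $k$. So $\xi_1$ is bounded on $\gamma$. It follows that $\gamma$ has finite length and that $\xi_2\to\infty$ along it.

For $\eta'<\eta$, Lemma \ref{rect} shows that $\gamma_{\eta'}$ stays between $\ell$ and $\gamma$. Each of its points therefore precedes a point of $\gamma$, so $\gamma_{\eta'}$ is not longer than $\gamma$. This contradicts Step 1.
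\end{proof}

\subsection{Refocusing}

Consider, for any metric, a strip $\Omega$ bounded by incomplete geodesics $\ell$ and $\ell'$. Denote the end coordinates by $(q,p)$ and $(q',p')$. We say that $\Omega$ has \emph{property (P)} if the pencils of $\ell$ and $\ell'$ have the same geodesics in $\Omega$, and $p'/p$ is constant on them.

Suppose only that the two pencils have the same geodesics in $\Omega$. Nearby geodesics then have end coordinates at both $\ell$ and $\ell'$, and we have
\[
q'(0,p)=0,\qquad p'(0,p)=P(p),
\]
where $P$ is a diffeomorphism of $(0,\infty)$. The Wronskian is constant along a geodesic, so $dq'\wedge dp'=\pm\,dq\wedge dp$ by Lemma \ref{end}. Hence $\partial_qq'(0,p)=\pm(dP/dp)^{-1}$.

Let $j$ be the Jacobi function with $j=0$ and $\dot j=1$ at the first end, and let $D(q,p)$ be its value at the second end. By Lemma \ref{end}, $D=\pm pp'\,\partial_pq'$. Therefore
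\begin{equation}\label{D}
D(0,p)=0,\qquad \partial_qD(0,p)=\pm\, p\,P(p)\,\frac{d}{dp}\Big(\frac{dP}{dp}\Big)^{-1}.
\end{equation}
An affine diffeomorphism of $(0,\infty)$ is linear. So (P) is equivalent to $\partial_qD(0,\cdot)\equiv0$.

\begin{proposition}\label{P}
If $g$ has no conjugate points, every strip $\Omega$ has property (P) and is foliated by the common pencil. Its boundary geodesics have the same multiplier and belong to different null foliations.
\end{proposition}

\begin{proof}
A non-zero Jacobi function that vanishes at a finite end of a geodesic has no interior zero. Otherwise, moving the first zero slightly inside would produce conjugate points.

So for each $s$, the map sending $p$ to the point where the pencil geodesic $(0,p)$ meets $c_s$ is a local diffeomorphism $(0,\infty)\to c_s$. It commutes with $\tau$, so it is a diffeomorphism. Hence the pencil of $\ell$ foliates $\Omega$. Let $r$ be the arc length from the end along its leaves. This function is $\tau$-invariant, and by Lemma \ref{gauss} we have $dr=\epsilon g(\mathbf n,\cdot)$, where $\mathbf n$ is the unit tangent of the leaves. Similarly the pencil of $\ell'$ gives $r'$, with $dr'=-\epsilon g(\mathbf n',\cdot)$. Here both $\mathbf n$ and $\mathbf n'$ point from $\ell$ to $\ell'$.

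At a critical point of $r+r'$ on $c_0$, the vector $\mathbf n-\mathbf n'$ is orthogonal to $c_0$. But $\mathbf n$ and $\mathbf n'$ lie on the same branch of a unit hyperbola, so their difference is zero or longitudinal. Two longitudinal vectors are never orthogonal. Thus some geodesic $\gamma$ belongs to both pencils, and so do all its translates $\tau^n\gamma$.

Any other leaf of the first pencil lies between some $\tau^n\gamma$ and $\tau^{n+1}\gamma$. It therefore tends to $(0,0)$ in the chart of $\ell'$, and by Lemma \ref{end} it belongs to the second pencil. The two foliations coincide, and $r+r'$ is constant.

By the first remark, $D\ge0$ near the pencil. Since $D(0,p)=0$, we get $\partial_qD(0,p)=0$, which is (P). The relation $P(\mu p)=\mu'P(p)$ then gives $\mu=\mu'$.

Finally, suppose that $\ell$ and $\ell'$ belong to the same foliation. By Lemma \ref{strip}, a leaf of it in $\Omega$ approaches one of them in the direction of $\tau$ and the other in the direction of $\tau^{-1}$. Then $\mu$ and $\mu'$ lie on opposite sides of $1$, a contradiction.
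\end{proof}

\subsection{The circle action}

\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{flat}, we may assume that there is a strip. Its boundary geodesics are hyperbolic leaves by Proposition \ref{inc}, so each of them bounds a second strip. Continuing in this way gives a sequence of strips whose boundaries belong alternately to $\F_1$ and $\F_2$. These boundaries cannot accumulate, because the closed leaves of the two foliations form disjoint closed sets. So the closed strips cover $\widetilde T$, and all their boundaries have the same multiplier $\mu$.

Let $\ell$ be one of these boundaries. By Lemma \ref{gauss} and Proposition \ref{P}, $\Exp_\ell$ is a diffeomorphism from a set $\{U>0,\ -r_-^2<2UV<r_+^2\}$ onto the union of $\ell$ and the two adjacent strips. In this chart put
\[
K_\ell=U\partial_U-V\partial_V .
\]
On an adjacent strip, $r^2=|2UV|$ and $U=rp$. So $K_\ell$ is characterized there by $K_\ell\,r=0$ and $K_\ell\log p=1$. Since $r+r'$ and $p'/p$ are constant, $K_\ell=K_{\ell'}$ on the strip.

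We obtain a smooth field $K$ on $\widetilde T$. It does not depend on the normalization of $u$, so it descends to $T$. Its flow at time $\log\mu$ is $\tau$, so it generates a circle action on $T$.

By Lemma \ref{gauss}, the function $UV$ has the same gradient for $g$ and for $2\,dU\,dV$. The difference of the inverse metrics therefore annihilates $d(UV)$, whose kernel is spanned by $K$. Thus
\[
g^{-1}=(2\,dU\,dV)^{-1}+\varphi_\ell\,K\otimes K
\]
for a smooth function $\varphi_\ell$. The determinant is $-(1-2UV\varphi_\ell)$, so $1-2UV\varphi_\ell>0$.

Let $h^{-1}$ be the average of $g^{-1}$ over the circle action. It is given by the same formula, with the average $\bar\varphi_\ell$ in place of $\varphi_\ell$. So $h$ is Lorentzian, $K$ is a Killing field of $h$, and $g^{-1}-h^{-1}$ is a multiple of $K\otimes K$. For $h$ we compute
\[
f=\frac{-2UV}{1-2UV\bar\varphi_\ell},\qquad dx=\pm\frac{d(UV)}{\sqrt{1-2UV\bar\varphi_\ell}} .
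\]
Hence $f$ vanishes exactly on the geodesics $\ell$, and $|f'|=2$ there. Along each $\ell$, the metrics $g$ and $h$ have the same area form and $g(K,\cdot)=h(K,\cdot)$. So the null orbits alternate between the null foliations of $h$ as well, and $g$ is balanced.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hopf}]
A non-flat torus without conjugate points has an incomplete null geodesic, by Theorem \ref{B}.

Along a closed curve transverse to the orbits, $K$ enters each quadrant of the light cone through one null direction and leaves through the other, into the next quadrant. So $K$ has non-zero winding number relative to the null directions. Now $K$ is homotopic to a constant field. So are the null fields of a flat torus, which is complete \cite{C} and hence a quotient of the Minkowski plane by translations. Thus $g$ is not homotopic to a flat metric.

Conjugate points persist under perturbation, so the metrics without them form a closed set. If such a metric is flat, every nearby non-flat metric has conjugate points, by what we just proved. If it is not flat, a small perturbation near one point of a closed null geodesic changes its multiplier and leaves the others fixed. By Theorem \ref{B}, this creates conjugate points.
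\end{proof}

\section{Deformations of a strict torus}\label{s6}

Fix a strict metric $g_0$. By Theorem \ref{B}, each of its null foliations has finitely many closed leaves, all hyperbolic and with the same multiplier. For $g$ close to $g_0$, the closed leaves are the continuations of these. They are incomplete, and their multipliers lie on the same side of $1$.

\subsection{Pencils and critical geodesics}

\begin{lemma}\label{balP}
If $g$ is balanced and close to $g_0$, its strips have property (P), and the pencils consist of the geodesics orthogonal to $K$.
\end{lemma}

\begin{proof}
Write $g^{-1}=h^{-1}+\varphi K\otimes K$. By non-degeneracy, $1+\varphi f>0$. Since $g(K,K)=f/(1+\varphi f)$, the null orbits of $K$ are closed null geodesics of $g$. There are no others, since $x$ would have a critical point on such a geodesic inside a band. So the strips of $g$ are the bands of $h$.

On a band, put $dr=dx/\sqrt{|f|}$, $d\theta=dy+b\,dx/f$ and $\epsilon=-\operatorname{sign}f$. Then $K=\partial_\theta$ and $h=\epsilon(dr^2-|f|\,d\theta^2)$. Hence
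\begin{equation}\label{G}
g=\epsilon(dr^2-G^2d\theta^2),\qquad G^2=\frac{|f|}{1+\varphi f}.
\end{equation}
The curves $\theta=\text{const}$ are transversal geodesics orthogonal to $K$. They cannot cross a null orbit, where $K^\perp$ is null. By Lemma \ref{end}, they have end coordinates at both boundaries.

The Jacobi function of the variation $\partial_\theta$ is $\pm G$. Let $\lambda$ be the common value of $|f'|$ at the zeros. At arc length $t$ from either end, $G\sim\lambda t/2$. By Lemma \ref{end}, $q$ is constant in $\theta$, so it is zero by $\tau$-equivariance. The same lemma then gives $|d\log p/d\theta|=\lambda/2$.

Likewise $q'=0$ and $|d\log p'/d\theta|=\lambda/2$. The two derivatives have the same sign, because $\mu$ and $\mu'$ lie on the same side of $1$. Thus $p'/p$ is constant.
\end{proof}

\begin{lemma}\label{crit}
Every critical geodesic of $g_0$ belongs to a pencil and is non-null.
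\end{lemma}

\begin{proof}
We use the description of geodesics in Section \ref{s4}. A null geodesic is either a null orbit of $K$, or has $\dot x$ constant and non-zero and is stopped. In both cases it is incomplete, and the Jacobi function $1$ shows that it is not critical.

Consider a non-null geodesic with $C\ne0$. If $\dot x\equiv0$, then $\epsilon\kappa$ is a negative constant, and there are two independent positive Jacobi functions. If $\dot x$ vanishes once, Lemma \ref{len} applies, with $L'>0$.

If $\dot x$ has no zero, then at each end the geodesic is stopped, or $x$ tends to a critical point where $\epsilon f=E$. The second alternative cannot hold at both ends, since the geodesic would pass two consecutive zeros of $f$ in the same direction. So $\int dt/\dot x^2$ converges at one end.

None of these geodesics is critical. The remaining ones are non-null with $C=0$, and Lemma \ref{balP} applies.
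\end{proof}

\subsection{Stability}

\begin{proof}[Proof of Theorem \ref{C}]
A metric close to $g_0$ is not flat. If it has no conjugate points, it is balanced by Theorem \ref{B}.

Conversely, suppose that balanced metrics $g_n\to g_0$ have geodesics $\gamma_n$ with conjugate points. By Lemmas \ref{limit} and \ref{crit}, we may assume that lifts of the $\gamma_n$ converge to a pencil geodesic $\gamma_0$ of $g_0$, with end coordinates $(0,p_0)$. By Lemma \ref{end}, for large $n$ the geodesic $\gamma_n$ has end coordinates at both ends, and $(q_n,p_n)\to(0,p_0)$. Moreover the functions $D_n$ converge smoothly to $D_0$ near $(0,p_0)$. By Lemma \ref{balP} and \eqref{D},
\[
D_n(q,p)=q^2S_n(q,p),\qquad S_n\to S_0\ \text{ uniformly near }(0,p_0).
\]

We claim that $S_0(0,p_0)>0$. The Killing flow of $g_0$ preserves $\ell$ and rescales $u$. So $K=\lambda_0(u\partial_u-v\partial_v)$ in the chart of $\ell$, for some $\lambda_0\ne0$. Letting $u\to0$ in $C=g_0(K,\dot\gamma)$ gives $|C|=|\lambda_0qp|$.

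For small $q\ne0$, the $g_0$-geodesic $(q,p)$ crosses the band of $\gamma_0$. It passes exactly one end of that band, and turns in the adjacent one. By \eqref{term},
\[
D_0(q,p)=2C^2L'(C^2)\ge2\lambda_0^2\,q^2p^2\inf L' .
\]
Strictness proves the claim. Hence $D_n(q_n,p_n)\ge0$ for large $n$.

Let $l_n$ be the length of $\gamma_n$, and let $j_n$ be its Jacobi function with $j_n(0)=0$ and $\dot j_n(0)=1$. We have just shown that $j_n(l_n)\ge0$. If $j_n$ vanished in $(0,l_n)$, it would change sign there, and so it would have a second zero in $(0,l_n]$. The curvatures are uniformly bounded, so zeros of $j_n$ are at least some $\delta>0$ apart. Thus $j_n$ would vanish in $[\delta,l_n-\delta]$.

But $l_n\to l_0$, and the coefficients of \eqref{J} converge boundedly and pointwise. So $j_n$ converges uniformly to $j_0$, which is a multiple of $G$ and is positive on $(0,l_0)$. Hence $j_n$ has no zero in $(0,l_n)$ for large $n$. By Sturm's theorem $\gamma_n$ has no conjugate points, a contradiction.

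Finally, $g_0$ satisfies (a) and has equal slopes, so $g_0^{-1}+\varphi K\otimes K$ defines a balanced metric for all small $\varphi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{noK}]
Take $g_0=g_{CP}$ and $K=X\partial_X+Y\partial_Y$. Choose a point $(r_0,\theta_0)$ of a band where $\partial_r\kappa\ne0$. Choose a real-analytic function $\varphi$ on $T$ whose $4$-jet at this point is $(r-r_0)^3(\theta-\theta_0)$; a trigonometric polynomial will do. For small $t\ne0$, the analytic metric $g$ with
\[
g^{-1}=g_{CP}^{-1}+t\varphi\,K\otimes K
\]
has no conjugate points, by Theorem \ref{C}.

By \eqref{G}, its curvature is $\kappa=-\epsilon G_{rr}/G$. At the chosen point we find $\kappa_r\ne0$, $\kappa_\theta=0$ and $\kappa_{r\theta}=3\epsilon tf\ne0$. So $\partial_\theta\,g^{-1}(d\kappa,d\kappa)=2\epsilon\kappa_r\kappa_{r\theta}\ne0$ there.

The functions $\kappa$ and $g^{-1}(d\kappa,d\kappa)$ thus have independent differentials at one point, and by analyticity on a dense open set. A local Killing field annihilates both functions, so it is zero.
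\end{proof}

\end{document}
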